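\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{remark}[thm]{Remark}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\HFK}{\widehat{\mathrm{HFK}}}
\newcommand{\HF}{\widehat{\mathrm{HF}}}
\newcommand{\CFT}{\mathrm{CFT}}
\newcommand{\br}{\mathrm{br}}

\begin{document}
\title{Heegaard Floer homology and unknotting tunnels}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove a surgery formula for the rank of knot Floer homology under rational replacement of an edge of a theta-curve. It applies to all the cabling operations which build tunnel number one knots. As a result, only finitely many tunnel number one knots have knot Floer homology of a given rank, and this rank is at least $2b-1$, where $b$ is the bridge number. We also show that a closed three-manifold is obtained by surgery on at most finitely many tunnel number one knots.
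\end{abstract}

\section{Introduction}
Suppose that $\Theta\subset S^3$ is a theta-curve, that is, an embedded graph with two vertices joined by three edges $e,f$ and $g$. Deleting one edge leaves a knot, and we write $K_e=f\cup g$, $K_f=e\cup g$ and $K_g=e\cup f$. Choose a ball $B$ which is a regular neighborhood of $g$. Outside $B$, the edges $e$ and $f$ form a tangle $T$ with four ends. For a slope $\sigma$ on the four-punctured sphere $\partial B\setminus T$, fill $B$ with the rational tangle whose strands are separated by a disk with boundary $\sigma$. If the result is a knot, we call $\sigma$ a \emph{knot slope} and denote the knot by $K_\sigma$. Otherwise $\sigma$ is a \emph{link slope}. Joining the two strands in $B$ by the standard arc dual to the disk turns $K_\sigma$ into a theta-curve $\Theta_\sigma$, and we call this arc the \emph{new edge}. The slope which gives back $\Theta$ is denoted by $\infty$.

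For Dehn surgery on a knot, the Floer homology of the core of the new solid torus was studied by Eftekhary \cite{Ef}, who used it to distinguish the results of different surgeries. The present paper treats the corresponding question for the operation $\Theta\mapsto\Theta_\sigma$. By work of Cho and McCullough \cite{CM1}, repeating this operation produces every knot of tunnel number one.

Some notation is needed for the statements. We work over $\F=\Z/2\Z$ and set $k(K)=\dim\HFK(K)$. Let $s(\Theta)$ be the dimension of the sutured Floer homology \cite{Ju} of the exterior of $\Theta$, with one meridional suture for each edge. One always has $s(\Theta)\geq k(K_e)$, and we call the edge $e$ \emph{inert} if equality holds. The distance $\Delta(\sigma,\tau)$ between two slopes is half of their geometric intersection number.

\begin{thm}\label{thm:formula}
Suppose that the edge $e$ of $\Theta$ is inert, and let $T$ be obtained by removing a neighborhood of another edge $g$. Set
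$$m=k(K_g),\qquad r=\tfrac12\big(k(K_e)-k(K_g)\big).$$
Then $r\geq0$, and there are link slopes $\rho_1,\dots,\rho_m$ at distance one from $\infty$ and positive integers $n_1,\dots,n_r$ such that, for every knot slope $\sigma\neq\infty$,
$$s(\Theta_\sigma)=k(K_\sigma)=\sum_{j=1}^m\Delta(\sigma,\rho_j)+4\,\Delta(\sigma,\infty)\sum_{i=1}^r n_i .$$
In particular, the new edge of $\Theta_\sigma$ is inert.
\end{thm}

The last sentence allows the formula to be iterated, and this gives the main result of the paper. We write $\br(K)$ for the bridge number.

\begin{thm}\label{thm:main}
For each $N$, only finitely many knots $K\subset S^3$ of tunnel number one satisfy $\dim\HFK(K)\leq N$. Moreover, every knot of tunnel number one satisfies
$$\dim\HFK(K)\geq 2\,\br(K)-1.$$
\end{thm}

The botany problem asks how many knots have a given knot Floer homology. Hedden and Watson \cite{HW} showed that the number is often infinite. This already happens among Kanenobu's three-bridge knots \cite{Ka,HW}, so the first statement fails for tunnel number two. The inequality is an equality for the torus knots $T_{n,n+1}$. It fails for the $(2,3)$-cable of the right-handed trefoil, which has rank five and bridge number four.

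For $(1,1)$-knots, finiteness follows from their genus one Heegaard diagrams, in which the rank is the number of intersection points \cite{GMM,Ra}. Knots of tunnel number one form a much larger class, since their genus one bridge numbers are unbounded \cite{JT}, and their genus two diagrams do not display the rank. The bound of Juh\'asz, Miller and Zemke \cite{JMZ} goes in the other direction: it estimates the bridge number from below by a torsion order.

Osoinach \cite{Os} constructed infinitely many knots with the same $0$-surgery. Such families cannot consist of tunnel number one knots.

\begin{thm}\label{thm:surgery}
For each $N$, only finitely many knots $K$ of tunnel number one have a surgery with $\dim\HF(S^3_{p/q}(K))\leq N$ and $q\neq0$, and these knots satisfy $\br(K)\leq N+1$. In particular, a closed three-manifold is obtained by non-trivial surgery on at most finitely many tunnel number one knots.
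\end{thm}

We also obtain the tunnel number one case, for knots, of Greene's conjecture \cite{Gr} that there are finitely many quasi-alternating links of each determinant.

\begin{cor}
There are finitely many quasi-alternating knots of tunnel number one with a given determinant.
\end{cor}
\begin{proof}
For a quasi-alternating knot, $k(K)$ equals the determinant \cite{MO}. Apply Theorem~\ref{thm:main}.
\end{proof}

These results fall short of the central open problems on Floer homology and surgery. They do not prove the Berge conjecture, and they do not classify the homology sphere L-spaces, even in Heegaard genus two.

The proof relies on Zibrowius's immersed curves for tangles \cite{Z1,Z2}, which we recall in section 2. The new step is in section 3. There, one coefficient of the curvature equation of his complex shows that an inert edge forces the curves into a very restricted position. Section 4 deduces Theorem~\ref{thm:formula}. Section 5 combines it with the cabling sequences of Cho and McCullough, and section 6 contains the application to Dehn surgery.

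\section{Floer complexes of theta-curves and tangles}

A theta-curve is described by a Heegaard diagram for $S^3$ with three marked points $z_e,z_f,z_g$. One cones off these points in each handlebody, in the complement of the compressing disks. Let $C_e(\Theta)$ be the complex over $\F[U]$ which counts the holomorphic disks $\phi$ with $n_{z_f}(\phi)=n_{z_g}(\phi)=0$, with weight $U^{n_{z_e}(\phi)}$. This is a specialization of the complex of Alishahi and Eftekhary \cite{AE}.

At $U=0$ the homology has dimension $s(\Theta)$, and at $U=1$ it is $\HFK(K_e)$. The exponent of $U$ is a difference of Alexander gradings, so the homology over the field $\F(U)$ also has dimension $k(K_e)$. A minimal model of $C_e(\Theta)$ has $s(\Theta)$ generators. Thus $s(\Theta)\geq k(K_e)$, and
\begin{equation}\label{eq:inert}
e\text{ is inert if and only if a minimal model of }C_e(\Theta)\text{ has zero differential.}
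\end{equation}

Now let $T$ be a four-ended tangle without closed components, and let $S$ be its four-punctured boundary sphere. A \emph{parametrization} consists of four arcs $a,b,c,d$ which join the ends of $T$ into a circle. We label the ends by
$$1=d\cap a,\qquad 2=a\cap b,\qquad 3=b\cap c,\qquad 4=c\cap d.$$
The circle divides the sphere into a front and a back. We only use parametrizations in which one strand joins $1$ to $3$ and the other joins $2$ to $4$.

Let $\mathcal A$ be the algebra of $4\times4$ matrices over $\F[p_1,\dots,p_4,q_1,\dots,q_4]$ generated by the four diagonal idempotents, indexed by the arcs, the scalars $U_i=p_iq_i$, and the arrows
$$d\xrightarrow{p_1}a\xrightarrow{p_2}b\xrightarrow{p_3}c\xrightarrow{p_4}d,\qquad
d\xleftarrow{q_1}a\xleftarrow{q_2}b\xleftarrow{q_3}c\xleftarrow{q_4}d .$$
We use the following four results of Zibrowius.

\medskip\noindent\textbf{(Z1)} \cite{Z1}. The generalised peculiar module $\CFT^-(T)$ is a finitely generated graded curved complex over $\mathcal A$, well defined up to homotopy, with
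\begin{equation}\label{eq:curv}
\partial^2=p_1p_2p_3p_4+q_1q_2q_3q_4+U_1U_3+U_2U_4 .
\end{equation}
After cancellation we may assume that no arrow of $\partial$ is labelled by an idempotent. We write $V_a,V_b,V_c,V_d$ for the vector spaces of generators of this reduced model.

\medskip\noindent\textbf{(Z2)} \cite{Z1,Z2}. The reduction modulo all $U_i$ is classified by a collection $\gamma$ of immersed closed curves in $S$ with local systems, which is independent of the parametrization. Put $\gamma$ in minimal position with the arcs, which cut it into \emph{segments}. Then $V_a$ is the sum of the fibers of the local systems over $\gamma\cap a$, and likewise for the other arcs. A segment on the front joining $a$ to $b$ gives an arrow from $a$ to $b$ labelled $p_2$. A segment on the back joining them gives an arrow from $b$ to $a$ labelled $q_2$. These arrows are isomorphisms of fibers, and there are no other arrows with these two labels.

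\medskip
For the next statement, present $S$ as the quotient of $\R^2\setminus\Z^2$ by the rotations through $\pi$ about lattice points. We do this so that $(0,0),(1,0),(0,1),(1,1)$ cover the ends $2,1,3,4$ respectively. The even and odd horizontal lattice lines then cover $a$ and $c$, and the even and odd vertical ones cover $b$ and $d$. For each slope there are two arcs of that slope joining ends in pairs.

\medskip\noindent\textbf{(Z3)} \cite{Z2}. Each component of $\gamma$ is rational or special. A \emph{rational} component lifts to a straight line of rational slope which misses the lattice. A \emph{special} component of length $n\geq1$ runs along one of the arcs of some slope and has trivial local system. It lifts to a small push-off of a line through lattice points, which passes $2n$ consecutive lattice points on one side, the next $2n$ on the other side, and so on with period $4n$. For each slope and each $n$, the two arcs of that slope carry the same number of special components of length $n$.

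\medskip\noindent\textbf{(Z4)} \cite{Z1}. For a knot slope $\sigma$, the Lagrangian Floer homology of $\gamma$ with the simple closed curve of slope $\sigma$ has dimension $2k(K_\sigma)$. If no component of $\gamma$ is homotopic to that curve, this dimension is their minimal intersection number.

\medskip
Here and below, components and intersection points are counted with the dimensions of their local systems.

The curves carry the two-variable Alexander grading of $T$. Going once around a rational component changes this grading by the sum of the classes of small loops around the two ends which it encloses. This sum has to vanish in the first homology of the tangle exterior, so the two ends lie on the same strand. Thus \emph{every rational component has a link slope}.

\begin{lem}\label{lem:site}
Let $\sigma$ be the slope of $a$, and let $e$ be the strand ending at $4$. Then $V_a\otimes\F[U_4]$, with the arrows of $\partial$ labelled by powers of $U_4$, is a minimal model of $C_e(\Theta_\sigma)$. In particular, $s(\Theta_\sigma)=|\gamma\cap a|$.
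\end{lem}
\begin{proof}
There is a homomorphism $\mathcal A\to\F[U_4]$ which sends the idempotent of $a$ to $1$, fixes $U_4$, and kills the other generators. It kills the right-hand side of \eqref{eq:curv}. The complex in the statement is the base change of the reduced model, and base change preserves homotopy equivalences. So we may compute its homotopy type from a Heegaard diagram for $T$.

In the diagrams of \cite{Z1}, the parametrizing circle is an $\alpha$-circle, and $p_i,q_i$ are marked points on its two sides at the end $i$. After base change we keep the generators which occupy $a$, and the disks which miss all marked points except $p_4$ and $q_4$. Such disks have no boundary on $b$, $c$ or $d$.

Attach a tube to the surface at the ends $1$ and $2$, close up $a$ over the tube, and erase $b,c,d$. Place marked points at $3$, at $4$ and on the tube. This is a diagram for $\Theta_\sigma$. Indeed, the strands of $T$ are joined at a vertex in the $\beta$-handlebody by an arc parallel to $a$. They are joined at a vertex in the $\alpha$-handlebody by an arc parallel to $c$. The new edge connects these vertices through the marked point on the tube. The generators of this diagram, and its disks which miss the marked points at $3$ and on the tube, are exactly the ones we kept.
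\end{proof}

\section{The curves associated with an inert edge}

In this section $e$ is an inert edge of $\Theta$, and $T$ is obtained by removing a neighborhood of $g\neq e$. Call a parametrization \emph{adapted} if $a$ has slope $\infty$, the strand $e$ joins $2$ to $4$, and $f$ joins $1$ to $3$. To find one, take an arc $a$ of slope $\infty$ and label its endpoint on $e$ by $2$. Then complete it to a parametrization, applying a half twist along $c$ if necessary. The Dehn twist along the curve of slope $\infty$ takes adapted parametrizations to adapted ones. In the plane it acts by a shear $(x,y)\mapsto(x\pm2y,y)$.

\begin{lem}\label{lem:key}
In any adapted parametrization, each point of $\gamma\cap a$ is an endpoint of a segment which runs to $b$.
\end{lem}
\begin{proof}
Consider the following coefficients of $\partial$:
\begin{itemize}
\item $\Phi,\Psi:V_a\to V_a$, the coefficients of $U_4$ and $U_2$;
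\item $P,P':V_a\to V_b$, the coefficients of $p_2$ and $p_2U_4$;
\item $Q,Q':V_b\to V_a$, the coefficients of $q_2$ and $q_2U_4$.
\end{itemize}
The monomial $U_2U_4$ from $a$ to $a$ has exactly four factorizations into two non-constant monomials of $\mathcal A$. They are
$$U_2\cdot U_4,\qquad U_4\cdot U_2,\qquad p_2\cdot q_2U_4,\qquad p_2U_4\cdot q_2 .$$
Since the model is reduced, the coefficient of this monomial in \eqref{eq:curv} gives
$$\Phi\Psi+\Psi\Phi+Q'P+QP'=\mathrm{Id}_{V_a}.$$
By Lemma~\ref{lem:site} and \eqref{eq:inert} we have $\Phi=0$. Hence $v=QP'v$ whenever $Pv=0$, so $\ker P\subset\operatorname{im}Q$.

Suppose that neither segment at some point of $\gamma\cap a$ runs to $b$. By (Z2), the fiber over this point lies in $\ker P$ and meets $\operatorname{im}Q$ only in zero. This is a contradiction.
\end{proof}

In the plane the lemma has the following form.

\medskip\noindent$(*)$ \emph{Whenever a lift of $\gamma$ crosses an even horizontal line, one of the two adjacent segments ends on an even vertical line.}

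\begin{prop}\label{prop:curves}
Every rational component of $\gamma$ has a link slope at distance one from $\infty$. Every special component has slope $\infty$.
\end{prop}
\begin{proof}
Consider a component whose slope is not $\infty$. It lifts to a line, or to a small push-off of a line, with direction $(\rho,1)$ for a rational number $\rho$. Changing the adapted parametrization by a shear, we may assume that $|\rho|\leq1$.

Suppose first that the component is rational. The link slopes are those of the lines joining lifts of $2$ and $4$, so $\rho=p/q$ in lowest terms with $p$ and $q$ odd and $q>0$. The lift crosses the even horizontal lines at points whose first coordinates are $x_0+2jp/q$, for $j\in\Z$. Modulo $2$ these numbers form a coset of $\frac2q\Z$. One of them is therefore at distance at least $1-\frac1q$ from the even integers. The two segments at this point move horizontally by at most $|\rho|$. If $q\geq3$, then $|\rho|\leq1-\frac2q$, and $(*)$ fails. So $q=1$, which says that the slope has distance one from $\infty$.

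Suppose now that the component is special. By the symmetry in (Z3), we may replace it by a special component of the same slope along the arc which ends at $1$. Its lift crosses an even horizontal line arbitrarily close to a point with odd first coordinate. If $|\rho|<1$, this contradicts $(*)$. So $|\rho|=1$, and after a shear $\rho=1$.

The lattice points on the line are then alternately lifts of $1$ and of $3$. We order them by height. After a deck transformation, any given lift of $1$ is $(1,0)$, with predecessor $(0,-1)$ and successor $(2,1)$. There are two cases.

If the curve passes to the left of $(1,0)$, the upward segment from its crossing with $y=0$ ends on $x=1$. By $(*)$, the downward segment must reach $x=0$ before it reaches $y=-1$. So the curve also passes to the left of the predecessor.

If the curve passes to the right of $(1,0)$, the downward segment ends on $x=1$. By $(*)$, the upward segment must reach $x=2$ before it reaches $y=1$. So the curve also passes to the right of the successor.

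A special curve changes sides periodically. Thus there are consecutive lattice points on the line such that the curve passes to the right of the first and to the left of the second. If the first is a lift of $1$, this contradicts the second case. If the second is a lift of $1$, it contradicts the first case. Hence there is no special component of slope different from $\infty$.
\end{proof}

\section{The surgery formula}

\begin{proof}[Proof of Theorem~\ref{thm:formula}]
By Proposition~\ref{prop:curves} and (Z3), $\gamma$ consists of rational components and pairs of special components. The rational components have link slopes $\rho_1,\dots,\rho_m$ at distance one from $\infty$, listed with multiplicity. The pairs have lengths $n_1,\dots,n_r$, and each pair has one member along $a$ and one along $c$. We first identify $m$ and $r$.

The curve of slope $\infty$ meets each rational component twice, misses the special components, and is homotopic to none of them. Since $K_\infty=K_g$, (Z4) gives $m=k(K_g)$.

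The arc $a$ meets each rational component once. It meets a special component along $a$ twice, once for each change of side in a period, and it misses those along $c$. By Lemma~\ref{lem:site} and the inertness of $e$,
$$k(K_e)=s(\Theta)=m+2r .$$

Now let $\sigma\neq\infty$ be a knot slope and put $q=\Delta(\sigma,\infty)$. It differs from every $\rho_j$. We count intersections using straight representatives. These are in minimal position, since each lift of a component of $\gamma$ crosses each line of slope $\sigma$ once.

The simple closed curve of slope $\sigma$ meets the $j$-th rational component in $2\Delta(\sigma,\rho_j)$ points. It crosses each of $a$ and $c$ in $q$ points. A special component of length $n$ runs along its arc $4n$ times, so a pair of length $n$ contributes $8nq$ points. By (Z4),
$$k(K_\sigma)=\sum_j\Delta(\sigma,\rho_j)+4q\sum_i n_i .$$

Next take an arc of slope $\sigma$. It meets the $j$-th rational component in $\Delta(\sigma,\rho_j)$ points. Its interior crosses $a\cup c$ in $q-1$ points, and each crossing gives $4n$ intersections with a pair of length $n$. Each of its two endpoints gives $2n$ more, because one period of the special curve passes $2n$ lifts of that end. The total for the pair is $4nq$.

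Since $\sigma$ is a knot slope, this arc joins the two strands of $T$. It may therefore serve as the arc $a$ of a parametrization. Lemma~\ref{lem:site} then shows that $s(\Theta_\sigma)$ is given by the same expression as $k(K_\sigma)$.
\end{proof}

All the distances in the formula are positive, so it implies
\begin{equation}\label{eq:growth}
k(K_\sigma)\geq m+4r=2k(K_e)-k(K_g).
\end{equation}

\begin{remark}
Take $K_e$ to be the trefoil and $g$ either half of it, with $e$ its unknotting tunnel. Then $m=r=n_1=1$, and the slopes at distance one from $\infty$ give the pretzel knots $P(-2,3,n)$. The formula reads $k=|n-2|+4$. For $n=1,3,5,7$ this gives $5,5,7,9$, the known ranks for $T_{2,5}$, $T_{3,4}$, $T_{3,5}$ and $P(-2,3,7)$.
\end{remark}

\section{Finiteness results for tunnel number one knots}

We need two theorems of Cho and McCullough. Let $K$ be a non-trivial knot of tunnel number one. By \cite{CM1}, there is a \emph{cabling sequence} of theta-curves $\Theta_0,\dots,\Theta_n$, with distinguished edges $e_i$, which has the following properties. Write $K_i$ for the knot obtained by deleting $e_i$ from $\Theta_i$.
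\begin{itemize}
\item $\Theta_0$ is planar, $K_1$ is a non-trivial two-bridge knot, and $K_n=K$.
\item $\Theta_{i+1}=(\Theta_i)_\sigma$, where the replaced edge is different from $e_i$ and $\sigma\neq\infty$. The edge $e_{i+1}$ is the new edge.
\end{itemize}
We call the other two knots contained in $\Theta_i$ the \emph{parents} of $K_i$.

Deleting one of the two unreplaced edges from $\Theta_\sigma$ gives the same knot as deleting it from $\Theta$. So, in the notation of the introduction, the parents of $K_{i+1}$ are $K_e=K_i$ and $K_f$. In particular, the parents of $K_1$ are trivial, and each parent of $K_i$ is trivial or equal to an earlier $K_j$.

The second theorem is the Tunnel Leveling Addendum of \cite{CM2}, which builds on \cite{GST}. It says that, for $i\geq1$, the number $\br(K_i)$ is either the sum of the bridge numbers of the parents $J,J'$ of $K_i$, or is equal to one of them. In both cases
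\begin{equation}\label{eq:bridge}
\br(K_i)\leq\br(J)+\br(J').
\end{equation}

Set $h(K)=\frac12(k(K)+1)$. This is a positive integer, and it equals $1$ for the unknot.

\begin{prop}\label{prop:add}
Every edge $e_i$ is inert. If $i\geq1$ and $J,J'$ are the parents of $K_i$, then
$$h(K_i)\geq h(J)+h(J').$$
\end{prop}
\begin{proof}
The exterior of $\Theta_0$ is a product sutured manifold, so $s(\Theta_0)=1$ and $e_0$ is inert. By Theorem~\ref{thm:formula} and induction, every $e_i$ is inert.

Since $K_1$ is a non-trivial two-bridge knot, $k(K_1)\geq3$. This is the inequality for $i=1$. Suppose that it holds for $K_i=K_e$, with parents $K_f$ and $K_g$, and that $g$ is the edge to be replaced. By \eqref{eq:growth},
$$h(K_{i+1})\geq2h(K_e)-h(K_g)\geq h(K_e)+h(K_f).$$
This is the inequality for $K_{i+1}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We have $\br=h$ for the unknot. Proposition~\ref{prop:add} and \eqref{eq:bridge} then give $\br(K_i)\leq h(K_i)$ by induction on $i$. For $i=n$ this is the stated inequality.

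Suppose that $k(K)\leq N$. By Proposition~\ref{prop:add}, the numbers $h(K_i)$ increase strictly with $i$. Hence $n\leq(N-1)/2$, and $k(K_i)\leq N$ for all $i$. It remains to show that each step offers finitely many possibilities, up to orientation-preserving homeomorphism of $S^3$.

In the first step $T$ is a trivial tangle. Its strands are separated by a disk of some slope $\rho$, and $k(K_1)=\Delta(\sigma,\rho)$. The Dehn twist along $\rho$ extends over $T$. The slopes with $1\leq\Delta(\sigma,\rho)\leq N$ fall into finitely many orbits under this twist. So there are finitely many possibilities for $\Theta_1$.

Now fix $\Theta_i$ with $i\geq1$, and one of the two choices for $g$. By Proposition~\ref{prop:add} we have $k(K_e)>k(K_g)$, so $r\geq1$ in Theorem~\ref{thm:formula}. Therefore
$$\Delta(\sigma,\rho_1)+4\Delta(\sigma,\infty)\leq k(K_{i+1})\leq N .$$
Since $\rho_1\neq\infty$, only finitely many slopes $\sigma$ satisfy this inequality.
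\end{proof}

\section{Dehn surgery on tunnel number one knots}

To pass from a knot to its surgeries we use the following estimate, which holds for all knots. It is a simple consequence of the mapping cone formula of Ozsv\'ath and Szab\'o \cite{OS}.

\begin{lem}\label{lem:surgery}
If $K\subset S^3$ is a knot and $q\neq0$, then
$$k(K)\leq2\dim\HF(S^3_{p/q}(K))+1.$$
\end{lem}
\begin{proof}
Let $G$ be a minimal model for the knot Floer complex of $K$ over $\F[U,V]$. It has $k=k(K)$ generators. Let $H$ be the homology of $G/(UV)$. The part of $H$ in Alexander grading $s$ is the group $H_*(\widehat A_s)$ of \cite{OS}. Under this identification, the maps $\widehat v_s$ and $\widehat h_s$ are the two components of the localization map
$$H\longrightarrow H[V^{-1}]\oplus H[U^{-1}]\cong\F[V^{\pm1}]\oplus\F[U^{\pm1}].$$
Let $Z$ be the kernel of this map. The mapping cone for $p/q$-surgery contains $|q|$ copies of each $\widehat A_s$, and the classes killed by both $\widehat v_s$ and $\widehat h_s$ survive in its homology. Thus
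$$\dim Z\leq\dim\HF(S^3_{p/q}(K)).$$

The quotient $H/Z$ is a finitely generated torsion-free module of rank two over $\F[U+V]$. So $U+V$ acts on it injectively, with a two-dimensional cokernel. It follows that the mapping cone of $U+V$ on $G/(UV)$ has homology of dimension at most $2\dim Z+2$. Since $U+V$ is not a zero divisor in $\F[U,V]/(UV)$, this cone is quasi-isomorphic to the complex
$$G'=G/(UV,U+V)$$
over $\F[U]/(U^2)$.

Write the differential of $G$ as $UD_1+VD_2$ plus terms of higher order. The quadratic terms of $\partial^2=0$ give
$$D_1^2=D_2^2=D_1D_2+D_2D_1=0 .$$
Hence $D=D_1+D_2$ has square zero, and its rank is at most $k/2$. The differential of $G'$ is $UD$, so
$$\dim H_*(G')=2k-2\operatorname{rank}D\geq k .$$
We conclude that $k\leq2\dim Z+2$. Since $k$ is odd, the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:surgery}]
By Lemma~\ref{lem:surgery}, a knot as in the statement has $k(K)\leq2N+1$. Theorem~\ref{thm:main} shows that there are finitely many such knots of tunnel number one, and that each has $\br(K)\leq N+1$. For the last assertion, take $N=\dim\HF(Y)$, where $Y$ is the given manifold.
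\end{proof}

\end{document}
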